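\documentclass[11pt]{amsart}

\usepackage{enumerate}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\mo}{{-1}}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\ang}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Elementary classification of limit groups}
\author{Claude}
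\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify limit groups, and more generally toral relatively hyperbolic groups, up to elementary equivalence: two non-abelian groups in this class have the same first-order theory if and only if their cores are isomorphic. The main step is that a hyperbolic tower over such a group is an elementary extension. We also prove that if $C$ is a hyperbolically embedded subgroup of a countable torsion-free group $H$ and $C\prec C'$, then $H\prec H*_CC'$. The proofs do not use the known solutions of Tarski's problem.
\end{abstract}

\maketitle

\section{Introduction}

Kharlampovich and Myasnikov \cite{KM06} and Sela \cite{Sel06} solved Tarski's problem by showing that all non-abelian free groups have the same first-order theory. Sela went on to classify torsion-free hyperbolic groups up to elementary equivalence \cite{Sel09}. In the form given by Guirardel, Levitt, and Sklinos \cite{GLS}, the complete invariant is the \emph{core}, the group that remains after all hyperbolic floors have been removed. The hard part of the classification, which \cite{GLS} takes as a black box, is that adding a floor gives an elementary extension.

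Limit groups, the finitely generated models of the universal theory of free groups, are central to all of this work. Yet the classification does not apply to a limit group that contains $\Z^2$. Such groups are toral relatively hyperbolic. For this class Groves constructed Makanin--Razborov diagrams \cite{Gro05}, and Perez \cite{Pez20} extended Perin's theorem \cite{Per11} that elementary embeddings come from towers. In the other direction, Andr\'e and Fruchter \cite{AF22} showed that a free product with $\Z$ preserves the $\forall\exists$-theory. To our knowledge, it was open whether towers over these groups are elementary extensions, and when two limit groups are elementarily equivalent.

We answer both questions. Our main result (Theorem~\ref{classification}) is that two non-abelian toral relatively hyperbolic groups are elementarily equivalent if and only if their cores are isomorphic. It rests on Theorem~\ref{towers}, which says that every tower over such a group is an elementary extension. For example,
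$$
\ang{a,b,t\mid [[a,b],t]=1}\ \prec\ \ang{a,b,t,x,y\mid [[a,b],t]=1,\ [x,y]=[a,b]}.
$$

Our starting point is the gap between existentially closed and elementary subgroups. Existentially closed embeddings of limit groups are described by extensions of centralizers \cite{KMS20}. Kharlampovich and Natoli \cite{KN20} showed that such an embedding need not be elementary, even between free groups. They also pointed out the elementary free group $\Z*(\Z\oplus\Q)$. We show that extending a centralizer by $\Q$, instead of by $\Z$, is always elementary. More generally, $H\prec H*_CC'$ whenever $C$ is hyperbolically embedded in a countable torsion-free group $H$ and $C\prec C'$ (Theorem~\ref{embedded}). The case of a free factor goes back to Sela's work on free products \cite{Sel10}. We then obtain a surface floor as a limit of long chains of extensions by $\Q$.

We use neither quantifier elimination nor test sequences, and from \cite{GLS} we take only group-theoretic statements. In the hyperbolic case we therefore get a new proof of Sela's theorem. The role of his bound on rigid and solid solutions \cite{Sel05} is played by a short argument with Stallings graphs, based on Jaikin-Zapirain's theorem on $L^2$-closures \cite{Jai24}. The bipartite graphs in that argument resemble the edge spaces of Louder and Wilton \cite{LW22}. Our normal forms are close to Heuer's $\Delta$-decompositions \cite{Heu20}. Embedding surfaces in extensions of centralizers is an idea from \cite{KM98}, and the proof that the theory determines the core follows the strategy of \cite{Sel09,Per11,GLS}.

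\section{Preliminaries}

We write $\equiv$ for elementary equivalence, $\prec$ for an elementary inclusion, and $F_\omega$ for the free group of countable rank. A group is \emph{toral relatively hyperbolic} if it is torsion-free and hyperbolic relative to finitely many finitely generated abelian subgroups. These groups are finitely presented and CSA, meaning that maximal abelian subgroups are malnormal. They include limit groups \cite{Dah03}.

A compact connected surface $\Sigma$ is \emph{non-exceptional} if it is a once-punctured torus or $\chi(\Sigma)\le-2$. We write $\Pi=\pi_1(\Sigma)$. An element of $\Pi$ is \emph{peripheral} if it is conjugate into a boundary subgroup.

\begin{definition}
A \emph{centered splitting} of $G$ is a graph of groups decomposition with vertex groups $\Pi,B_1,\ldots,B_n$, where $\Sigma$ is non-exceptional. It has one edge for each boundary component of $\Sigma$, identifying the boundary subgroup with a subgroup of some $B_j$.

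The group $G$ is a \emph{floor} over $H$ if $G=H*\Z$, or if $G$ has a centered splitting with $n=1$ and $B_1=H$ and there is a retraction $r:G\to H$ with $r(\Pi)$ non-abelian. A \emph{tower} over $H$ is the result of adding finitely many floors.

The group $G$ is an \emph{extended floor} over $B$ if $G\cong B*\Z$, or if $G$ has a centered splitting with $B\cong B_1*\cdots*B_n$ and there is a homomorphism $\Pi\to G$ that is a conjugation on each boundary subgroup, has non-abelian image, and is not an isomorphism onto a conjugate of $\Pi$. A group that is not an extended floor is a \emph{prototype}.
\end{definition}

Floors and extended floors are the simple and extended \'etages of \cite{GLS}. Toral relative hyperbolicity passes to free products and floors \cite{Dah03}, and to the vertex groups of a centered splitting \cite{GL15}.

\begin{theorem}\label{cores}
\cite{GLS}
Let $G$ be a finitely generated torsion-free CSA group.
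\begin{enumerate}
\item $G$ is obtained by finitely many extended floors from a prototype, which is unique up to isomorphism and is called the \emph{core} of $G$.
\item The core is a (possibly empty) free product of one-ended prototypes. No closed non-exceptional surface group is a prototype.
\item If $G$ is an extended floor over $B$, then $G*F$ is a floor over a copy of $B*F'$, for some finitely generated non-abelian free groups $F,F'$.
\end{enumerate}
\end{theorem}

A two-sided essential simple closed curve $c$ on $\Sigma$ defines a cyclic splitting of $\Pi$, and of any group having $\Pi$ as the center of a centered splitting. An element \emph{crosses} $c$ if it is hyperbolic in this splitting. Let $f$ be a homomorphism from the split group, and let $q$ commute with $f(c)$. We \emph{twist $f$ along $c$ by $q$} by conjugating the image of one side by $q$, or by multiplying the image of the stable letter by $q$.

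\begin{lemma}\label{multitwist}
\cite[Appendix]{GLS}
Let $\Sigma$ be non-exceptional, and let $f$ be a homomorphism from $\Pi$ to a torsion-free hyperbolic group that is injective on boundary subgroups and has non-abelian image. Then there is a product $\delta$ of Dehn twists along disjoint curves such that, for each $g\ne1$, we have $f\delta^n(g)\ne1$ for all large $n$.
\end{lemma}

The same holds for a toral relatively hyperbolic target. Indeed, long Dehn fillings that make the parabolic subgroups infinite cyclic give torsion-free hyperbolic quotients into which any prescribed finite set injects \cite{Osi07,DGO17}.

\begin{definition}
A \emph{$\Q$-extension} of $H$ is a group $H*_C(C\oplus\Q)$, where $C$ is a maximal abelian subgroup of $H$.
\end{definition}

We refer to \cite{DGO17} for hyperbolically embedded subgroups. They include the peripheral subgroups of relatively hyperbolic groups, and in a torsion-free group they are malnormal.

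\begin{lemma}\label{qext}
Let $H$ be obtained from a non-abelian toral relatively hyperbolic group by finitely many $\Q$-extensions. Then $H$ is torsion-free and CSA, and its maximal abelian subgroups are hyperbolically embedded.
\end{lemma}

\begin{proof}
In a torsion-free group hyperbolic relative to abelian subgroups, a maximal abelian subgroup is parabolic or can be added to the peripheral structure \cite{Osi06a}. Extending the same subgroup $m$ times amounts to extending it once by $\Q^m$, so we only need amalgams over finitely generated peripheral subgroups. These are again hyperbolic relative to abelian subgroups \cite{Osi06b}.
\end{proof}

Finally, let $\Phi$ be a finitely generated free group, $\CD$ the universal division ring of fractions of $\Q[\Phi]$, and $I$ the augmentation ideal. The free right module $I$ embeds in $I\otimes_{\Q[\Phi]}\CD$. For $K\le\Phi$, let $I_K$ be the right ideal generated by $\set{g-1:g\in K}$, which is the kernel of $\Q[\Phi]\to\Q[K\backslash\Phi]$. Let $V_K$ be its $\CD$-span and $d(K)=\dim V_K$. Then $V_{\ang{K,K'}}=V_K+V_{K'}$, and $d(K)$ is at most the rank of $K$.

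\begin{theorem}\label{jaikin}
\cite[Theorem~1.1 and Corollary~1.5]{Jai24}
Every finitely generated $K\le\Phi$ lies in a subgroup $\tilde K$, of rank at most that of $K$, such that $I\cap V_K=I_{\tilde K}$.
\end{theorem}

\section{Normal forms}

We show that the theory of a group with a tree-like normal form is controlled by the short relations among its letters. Alphabets may be infinite.

\begin{definition}
Let $X$ be a set with a fixed-point-free involution, $F(X)$ the group of reduced words over $X$, and $w\mapsto\bar w$ a homomorphism from $F(X)$ onto $G$. A \emph{normal form of width $k$} is a set of reduced words, called \emph{legal}, that contains $X$, is closed under inversion, and satisfies:
\begin{itemize}
\item (N1) a word is legal if and only if its subwords of length at most $k$ are legal;
\item (N2) each $g\in G$ is represented by exactly one legal word $\nu(g)$;
\item (N3) if $u,v$ are legal and $uv$ is reduced, then $u=u_0\alpha$, $v=\beta v_0$ and $\nu(\overline{uv})=u_0\gamma v_0$, where $\alpha,\beta,\gamma$ have length at most $k$.
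\end{itemize}
The normal form is \emph{rich} if for every $n$ some legal word has $n$ letters that occur in it exactly once, counting inverses. The \emph{letter structure} $\X$ is the set $X$ with relations for inversion, for legality of words of length at most $k$, and for the equations $\bar w=1$ with $w$ of length at most $3k$.
\end{definition}

By (N3), these equations present $G$. Suppose $\X\prec\X'$, and embed $\X'$ elementarily over $\X$ in an ultrapower. The word $\gamma$ in (N3) is definable from $\alpha$ and $\beta$, so the finite legal words over $X'$ form a subgroup $G(\X')$ of the ultrapower of $G$. This group contains $G$ and has a normal form with letter structure $\X'$.

\begin{theorem}\label{transfer}
Let $G$ have a normal form with letter structure $\X$.
\begin{enumerate}
\item If $\X\prec\X'$, then $G*F_\omega\prec G(\X')*F_\omega$.
\item If the normal form is rich, then $G\prec G*F_\omega$.
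\end{enumerate}
\end{theorem}

A free product $G*F(T)$ always carries the normal form in which a reduced word is legal when its subwords over $X$ are legal. The \emph{norm} of a word is the least number of legal words whose product it is. The norm is subadditive and does not increase on passing to a subword.

\subsection{Charts}

We work in an ultrapower $\CV$ of a large initial segment of the set-theoretic universe, taken with a countably incomplete ultrafilter $\CU$. Thus $\CV$ is $\aleph_1$-saturated. Until the end of Section~\ref{sec:truth}, groups, words, graphs, generated subgroups and free products are internal to $\CV$. In particular, words may have nonstandard length. The word \emph{finite} keeps its ordinary meaning.

Fix $G=G_0*F(T)$, where $G_0$ has a normal form of finite width $k$ and $T$ is internally countably infinite. Let $X$ be the alphabet of $G$ and $\Phi=F(X)$. For $K\le\Phi$, let $\Gamma_K$ be its Stallings graph, with base vertex $o$. If $K$ has finite rank, cutting at $o$ and at the branch vertices divides $\Gamma_K$ into finitely many \emph{arcs}. A \emph{short path} is a reduced path of length at most $k$.

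\begin{definition}
A subgroup $K\le\Phi$ is \emph{tame} if it has finite rank and only finitely many short paths in $\Gamma_K$ have illegal labels. A \emph{chart} is a pair $(K,S)$, where $K$ is tame and $S\subset X\cap K$ is finite and symmetric. Its group is
$$
G_{K,S}=\big(G*_{F(S)}K\big)*F_\omega .
$$
\end{definition}

Here $K=F(S)*K_0$ for some $K_0$, so the pushout $G*_{F(S)}K$ is $G*K_0$. We use the same notation for an element of $K$ and its image in $G_{K,S}$. The loops at $o$ labelled by $S$ are the \emph{petals}. If $E$ is the set of all other edges of $\Gamma_K$, or of all other arcs, then $K$ is a free factor of $F(S)*F(E)$. Hence
\begin{equation}\label{edges}
G_{K,S}\cong G*F(E)*F_\omega
\end{equation}
by an isomorphism that fixes $G$, evaluates the petals of a loop in $G$, and reads the rest of the loop as a word over $E$.

The subgroup generated by one legal word is tame. A Stallings graph of finite rank that is the union of the images of finitely many tame graphs is tame, because a short path inside an arc lifts to one of them. So the charts are directed under inclusion, and every word of finite norm lies in a chart.

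\begin{lemma}\label{normalize}
Let $K$ be tame and $m$ finite. There is a chart $(K',S)$ with $K\le K'$ such that, for every $w\in K$ of norm at most $m$, the word $\nu(\bar w)$ lies in $K'$ and equals $w$ in $G*_{F(S)}K'$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m\le1$ being clear. Write a word of norm $m$ as a reduced concatenation $uvw'$, with $u,v$ legal and $w'$ of norm $m-2$. Since $uv$ is illegal, the junction of $u$ and $v$ lies on an illegal short path of $\Gamma_K$. In the notation of (N3), there are thus finitely many possibilities for $\alpha$, for $\beta$, for $\gamma=\nu(\overline{\alpha\beta})$, and for the vertex at which $u_0$ ends. Put the letters of all these $\alpha,\beta,\gamma$ into $S$. Add to $K$ these letters and the label of an embedded path from $o$ to each of these vertices. Such labels have finite norm, so we obtain a chart. It contains $u_0$, and in its group $uvw'$ equals $u_0\gamma v_0w'$, which has norm less than $m$.
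\end{proof}

\subsection{Adapted charts}

Fix a countable $M\prec\CV$ containing $G$ and its normal form as elements. A finite set belongs to $M$ exactly when its elements do. So if $C\in M$ is tame, then $M$ contains each arc of $\Gamma_C$, each edge of an illegal short path, and each edge at finite distance from $o$.

\begin{lemma}\label{closure}
Let $C_0,K\le\Phi$ have finite rank, with $C_0\in M$. There is $C\in M$ of finite rank containing $C_0$, with $\Gamma_{C_0}\to\Gamma_C$ onto, such that the map $\Gamma_C\to\Gamma_{\ang{C,K}}$ has the following property.
\begin{itemize}
\item[$(*)$] If $\Delta\in M$ is a non-empty set of vertices of $\Gamma_C$ and $o\notin\Delta$, then some vertex of $\Delta$ is identified with no other vertex of $\Delta\cup\set o$.
\end{itemize}
\end{lemma}

\begin{proof}
Retracting $\Phi$ onto the subgroup generated by the labels of $\Gamma_{C_0}$ can only create more identifications, so we may assume that $\Phi$ is internally finitely generated. Among the finite-rank subgroups $B\in M$ containing $C_0$, choose one that minimizes the natural number $d(\ang{B,K})-d(B)$. By Theorem~\ref{jaikin} we may assume $I\cap V_B=I_B$. Let $\Gamma_C$ be the image of $\Gamma_{C_0}$ in $\Gamma_B$.

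Suppose $(*)$ fails for $\Delta$. Then $K_1=\ang{B,K}$ is a finite-rank overgroup of $B$ that identifies each vertex of $\Delta$ with another vertex of $\Delta\cup\set o$. By elementarity there is such an overgroup $K_2\in M$. The choice of $B$ gives
$$
\dim(V_{K_1}+V_{K_2})-d(K_2)\ \ge\ d(K_1)-d(B).
$$
Hence $V_{K_1}\cap V_{K_2}=V_B$, and so $I_{K_1}\cap I_{K_2}=I_B$.

The subgroups $K_1$ and $K_2$ define two partitions of $\Delta\cup\set o$. Form the bipartite multigraph whose vertices are their classes, with one edge for each element of $\Delta\cup\set o$. It is internally finite, it has an edge other than $o$, and only the endpoints of the edge $o$ can be leaves. So it contains a cycle. The alternating sum of the edges of this cycle is a non-zero element of $\Q[B\backslash\Phi]$ that vanishes in both $\Q[K_1\backslash\Phi]$ and $\Q[K_2\backslash\Phi]$. This contradicts $I_{K_1}\cap I_{K_2}=I_B$.
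\end{proof}

We will apply this lemma after a change of alphabet. Let $L\le\Phi$ be internally finitely generated and $Z\subset X\cap L$ internal and symmetric, and suppose that $(L,Z)$ contains every chart that belongs to $M$. Let $E$ be the set of edges of $\Gamma_L$ other than the petals labelled by $Z$. As in (\ref{edges}), we identify $G_{L,Z}$ with
$$
G'=G*F(E)*F_\omega .
$$
Let $X'\supset X$ be the alphabet of $G'$ and $\Phi'=F(X')$. Reading loops in $\Gamma_L$ gives an embedding $i:L\to\Phi'$ that sends legal words to legal words. Let $p:\Phi'\to\Phi$ fix $X$, send each edge to its label, and kill $F_\omega$. Then $pi$ is the identity. We call $i$ an \emph{unfolding}. We also allow the trivial unfolding, where $G'=G$ and $i=p$ is the identity.

Let $(C,R)\in M$ be a chart. The graph $\Gamma_{iC}$ is $\Gamma_C$ with some labels replaced by new letters, so $iC$ is tame. Moreover, \emph{the edges of $\Gamma_C$ that belong to $M$ keep their labels}. Indeed, such an edge has its label in $Z$, and its initial vertex is reached by a path in $M$ of finite norm, whose label therefore lies in $L$. So the edge maps to a petal of $\Gamma_L$.

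For a chart $(K,S)$ of $G'$, put
$$
S^\circ=(S\cap X)\setminus M,\qquad K_C=\ang{K,iC},\qquad B_C=\ang{iC,S^\circ},\qquad \Omega_C=G*_{F(R)}C.
$$
The graph $\Gamma_{B_C}$ is $\Gamma_{iC}$ with loops labelled by $S^\circ$ added at $o$. Thus $\Omega_C=G*_{F(R\cup S^\circ)}B_C$.

We say that $(C,R)\in M$ is \emph{adapted} to $(K,S)$ if $S\cap X\cap M\subset R$ and the map $\Gamma_C\cong\Gamma_{iC}\to\Gamma_{K_C}$ satisfies $(*)$. Lemma~\ref{closure}, applied to $pK$, shows that the adapted charts are cofinal among the charts in $M$. The same is true for charts adapted to finitely many given charts at once, possibly for different unfoldings. A chart adapted to $(K,S)$ is adapted to all smaller charts.

\begin{lemma}\label{adapted}
Let $(C,R)$ be adapted to $(K,S)$.
\begin{enumerate}
\item We have $K_C=B_C*D$, where $D$ has a finite basis with the following property. Every legal $v\in K_C$ is a product of elements of $B_C$ and of basis elements of $D$ and their inverses, such that the norms of the partial products have a finite bound.
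\item If $w\in K_C$ is legal and its image in $G*_{F(R\cup S^\circ)}K_C=\Omega_C*D$ lies in $\Omega_C$, then $w\in B_C$ and $p(w)$ is legal.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the petals of $\Gamma_{K_C}$ are the loops at $o$ labelled by $R\cup S^\circ$. By $(*)$, distinct vertices of $\Gamma_C$ that belong to $M$ have distinct images. In particular, a non-petal edge of $\Gamma_C$ that belongs to $M$ does not map to a petal.

(1) Consider any non-empty set of non-petal arcs of $\Gamma_C$. We claim that some non-petal edge of $\Gamma_{K_C}$ is crossed by these arcs exactly once in total. Choose a letter $x\in M$ that occurs on them, and let $\Delta_0\in M$ be the set of initial vertices of their edges labelled $x$. If $\Delta_0=\set o$, there is only one such edge, it belongs to $M$, and its image is as required. Otherwise apply $(*)$ to $\Delta_0\setminus\set o$.

Using the claim repeatedly, we number the non-petal arcs $e_1,\ldots,e_n$ and choose non-petal edges $\varepsilon_1,\ldots,\varepsilon_n$ of $\Gamma_{K_C}$ so that $\varepsilon_j$ is crossed once by $e_j$ and not by any $e_l$ with $l>j$. Thus $e_j=\lambda_j\varepsilon_j\mu_j$, where $\lambda_j$ and $\mu_j$ cross $\varepsilon_l$ only for $l>j$. Subdivide the arcs of $\Gamma_{K_C}$ at the endpoints of all $\varepsilon_j$ and $e_j$. Replacing each $\varepsilon_j$ by $e_j$ is a triangular change of basis of the fundamental groupoid. The graph with the new basis as its arcs contains $\Gamma_{B_C}$ as a subgraph. Extending a maximal tree of this subgraph gives $K_C=B_C*D$ and a finite basis of $D$.

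Call a path \emph{controlled} if it is a product of the new generators and their inverses, with a finite bound on the norms of the partial products. There are finitely many arcs, so a path of finite norm made of controlled arcs is controlled. By tameness the new generators have finite norm. By descending induction on $j$, each $\varepsilon_j=\lambda_j^\mo e_j\mu_j^\mo$ is controlled. Hence every legal loop is controlled. Closing up the partial products along the maximal tree changes their norms by a finite amount.

(2) Work in the free product of $G$ with the free group on the non-petal edges of $\Gamma_{K_C}$. A reduced path gives a reduced expression in this free product whenever its runs of petals are legal, because non-empty legal words are non-trivial in $G$. This applies to $w$.

The image of $w$ can also be written as $g_0c_1g_1\cdots c_sg_s$. Here the $c_j$ are non-trivial reduced loops in $\Gamma_C$ that avoid its petals, and $g_j\in G$ is non-trivial for $0<j<s$. The first and last edges of $c_j$ belong to $M$, and so do the edges of its illegal short subpaths. None of these edges maps to a petal, so this expression is reduced too. Comparing the two expressions and using (N2), we get $w=r_0c_1r_1\cdots c_sr_s$, where the $r_j$ are words in the petals. So $w\in B_C$.

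A short path in $\Gamma_{B_C}$ whose label has illegal image under $p$ consists of edges in $M$ and loops labelled by $S^\circ$. Its label is therefore unchanged by $p$, and it cannot occur in $w$.
\end{proof}

\subsection{Truth in charts}\label{sec:truth}

\begin{proposition}\label{truth}
Let $\phi$ be a formula in the language of groups and $a$ a finite tuple in $G$. For all sufficiently large charts $(K,S)$,
$$
G\models\phi(a)\iff G_{K,S}\models\phi(\nu(a)).
$$
\end{proposition}

\begin{proof}
We use induction on $\phi$, for all groups $G$ as above at once. Put $u=\nu(a)$. An equation satisfied by $a$ is satisfied by $u$ in large charts by Lemma~\ref{normalize}. The converse follows by evaluating in $G$. Boolean connectives cause no difficulty, since the charts are directed. If $G\models\phi(a,b)$, then $\nu(b)$ witnesses $\exists y\,\phi(u,y)$ in all large charts. It remains to show that if $G_{K,S}\models\exists y\,\phi(u,y)$ for cofinally many charts, then $G\models\exists y\,\phi(a,y)$.

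Choose $M$ containing $a$. By saturation there is a pair $(L,Z)$ as above with $G_{L,Z}\models\exists y\,\phi(u,y)$. Let $i$ be the corresponding unfolding, and let $v\in\Phi'$ be the normal form of a witness in $G'$. The words $iu$ are legal. By the induction hypothesis for $G'$, there is a chart $(K,S)$ of $G'$ such that $\phi(iu,v)$ holds in the group of every chart containing it.

Among the charts adapted to $(K,S)$ and containing $u$, choose $(C_1,R_1)$ so that the factor $D$ in Lemma~\ref{adapted}(1) has least rank. Let $(C,R)$ be a larger adapted chart. Then $B_C*D$ maps onto $K_C$, whose rank is at least as large, so $K_C=B_C*D$. The group of the chart $(K_C,S\cup R)$ is $\Omega_C*D*F_\omega$, once the unused free letters of $G'$ are absorbed into $F_\omega$. Therefore
\begin{equation}\label{stable}
\Omega_C*D*F_\omega\models\phi(u,v)
\end{equation}
for every $(C,R)$ containing $(C_1,R_1)$ and adapted to $(K,S)$.

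Next we rewrite $v$ as a legal word over $X$. Factor $v$ in $B_{C_1}*D$ as in Lemma~\ref{adapted}(1), with partial products of norm at most $m$. Let $(K_2,S_2)$ be a chart containing $(K_{C_1},S\cup R_1)$, given by Lemma~\ref{normalize} for $K_{C_1}$ and $2m$. Let $(C_2,R_2)$ contain $(C_1,R_1)$ and be adapted to $(K_2,S_2)$. Reduce the factorization of $v$ in $\Omega_{C_2}*D$ to get
$$
v=\sigma_0d_1\sigma_1\cdots d_n\sigma_n,
$$
where $\sigma_j\in\Omega_{C_2}$ and the $d_j$ are basis elements of $D$ or their inverses. Each $\sigma_j$ is the image of a consecutive subproduct of the original factorization, which has norm at most $2m$. By the choice of $(K_2,S_2)$, it is also the image of a legal word in $K_2$. By Lemma~\ref{adapted}(2) for $(K_2,S_2)$, it is represented by a legal word $w_j\in\ang{C_2,S_2^\circ}\le\Phi$.

Assign to the basis elements of $D$ distinct free letters from $T$ that lie outside $M\cup S_2$ and do not occur in $\Gamma_{C_2}$. They exist by saturation. If $t_j$ is the letter corresponding to $d_j$, then
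$$
v'=w_0t_1w_1\cdots t_nw_n
$$
is legal. Say $v'=\nu(b)$, with $b\in G$. We claim that $G\models\phi(a,b)$.

Take a chart $(K_3,S_3)$ of $G$ beyond which the induction hypothesis holds for $(a,b)$, such that $S_3$ contains $S_2^\circ$ and the letters $t_j$. Let $(C,R)$ contain $(C_2,R_2)$ and be adapted both to $(K,S)$ and, for the trivial unfolding, to $(K_3,S_3)$. By Lemma~\ref{adapted}(1), the chart $(\ang{K_3,C},S_3\cup R)$ has group $\Omega_C*F_\omega$. In this group $v'=\sigma_0t_1\sigma_1\cdots t_n\sigma_n$.

Write $C=F(R)*C'$, so that $\Omega_C=G_0*F(T)*C'$. The elements $u$ and $\sigma_j$ lie in the subgroup generated by $G_0$, $C'$ and the letters of $T$ in $R\cup S_2^\circ$. There is an isomorphism $\Omega_C*D*F_\omega\to\Omega_C*F_\omega$ that fixes this subgroup and sends each $d_j$ to $t_j$. By (\ref{stable}), $\Omega_C*F_\omega\models\phi(u,v')$, and the claim follows.
\end{proof}

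\subsection{Proof of Theorem~\ref{transfer}}

Now $G$ is an ordinary group. Put $W=G*F(T)$ with $T$ countably infinite. Proposition~\ref{truth} applies to $W^\CU$.

(1) Let $W_0$ be the set of elements of $W^\CU$ whose normal forms use only finitely many distinct letters. By (N3) it is a subgroup, and it contains $W$. We check the Tarski--Vaught criterion for $W_0\prec W^\CU$. Suppose $W^\CU\models\phi(a,b)$ with $a$ in $W_0$. Take a chart $(K,S)$ in which $\phi(\nu(a),\nu(b))$ holds, such that $S$ contains the letters of $a$. Apply (\ref{edges}) with $E$ the finite set of non-petal arcs. Then identify the resulting group with $W^\CU$ by an isomorphism that fixes $G^\CU$ and $S$ and sends $E$ to free letters outside $S$. This sends $\nu(a)$ to $a$, and $\nu(b)$ to a witness whose normal form uses finitely many letters.

Let $W'=G(\X')*F(T)$. By the Keisler--Shelah theorem we can choose $\CU$ so that there is an isomorphism $\X^\CU\to\X'^{\,\CU}$ fixing $X$. Extend it by the identity on $T^\CU$. Its restriction to any finite set is internal, so it can be applied letter by letter to the elements of $W_0$. By (N1) and (N3) this gives an isomorphism $W_0\to W_0'$ fixing $W$. Thus a tuple in $W$ satisfies the same formulas in $W$, $W^\CU$, $W_0$, $W_0'$, $W'^{\,\CU}$ and $W'$.

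(2) Suppose $W\models\phi(a,b)$ with $a$ in $G$. Write $b=w(c,t_1,\ldots,t_n)$, where $c$ is a tuple in $G$ and the $t_j$ are distinct free generators. By richness there are $g_1,\ldots,g_n\in G^\CU$ such that infinitely many letters occur exactly once in $\nu(g_j)$ and in no $\nu(g_l)$ with $l<j$. In any chart containing these words, $\nu(g_j)$ crosses exactly once some non-petal edge that the earlier words do not cross. So in (\ref{edges}) we may replace these $n$ edges by the $\nu(g_j)$ as free generators. For large charts we obtain an isomorphism $(W^\CU)_{K,S}\to W^\CU$ sending $\nu(a),\nu(c),\nu(g_j)$ to $a,c,t_j$. By Proposition~\ref{truth}, $W^\CU\models\phi(a,w(c,g_1,\ldots,g_n))$. By \L o\'s's theorem, $W\models\phi(a,b')$ for some $b'\in G$, and the Tarski--Vaught criterion applies. \qed

\section{Elementary extensions}

\subsection{Hyperbolically embedded subgroups}

\begin{theorem}\label{embedded}
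Let $C$ be an infinite proper hyperbolically embedded subgroup of a countable torsion-free group $H$. Let $C\prec C'$ and $H'=H*_CC'$. Then $H\prec H'$, and also $H\prec H*F_\omega\prec H'*F_\omega$.
\end{theorem}

\begin{proof}
We use the projection complex of the left cosets of $C$. By \cite[Sections~2.3 and~3.2]{Bal17} and \cite[Theorem~4.1]{BBFS19}, there are a proper left-invariant metric $d$ on $C$, a constant $\theta>0$, and equivariant projections $\pi_Y(Y')\subset Y$ of diameter at most $\theta$ between distinct cosets, such that the functions
$$
d_Y(Y',Y'')=\operatorname{diam}\big(\pi_Y(Y')\cup\pi_Y(Y'')\big)
$$
satisfy the strong projection axioms of \cite{BBFS19}. Put $\kappa=3\theta$. Distinct cosets $Y',Y''$ are \emph{adjacent} if $d_Y(Y',Y'')\le\kappa$ for every other coset $Y$. A sequence $Y_0,\ldots,Y_n$ of successively adjacent cosets is \emph{standard} if $d_{Y_j}(Y_{j-1},Y_{j+1})>\kappa$ for $0<j<n$. Any two cosets are joined by a unique standard path \cite[Proposition~2.3, Lemmas~2.4 and~3.1]{BBFS19}. Each side of a standard triangle consists of an initial part shared with one side, at most two further vertices, and a terminal part shared with the other side \cite[Lemma~3.6]{BBFS19}.

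Since $C$ is malnormal, $H$ acts freely on ordered pairs of distinct cosets. So we can choose points $z_Y(Y')\in\pi_Y(Y')$ equivariantly. Let $J$ be the set of elements $z_Y(Y')^\mo z_{Y'}(Y)$ with $Y,Y'$ adjacent, and let $X=(C\setminus\set1)\sqcup J$. Following the chosen points along the standard path from $C$ to $gC$ spells $g$ as
$$
c_0y_1c_1\cdots y_nc_n,\qquad c_j\in C,\quad y_j\in J,
$$
where trivial $c_j$ are omitted. Declare these words legal. They are characterized by the inequalities $d_C(y_j^\mo C,c_jy_{j+1}C)>\kappa$ for $0<j<n$. The left side is within $2\theta$ of $d(1,c_j)$, so the inequality fails for $c_j=1$ and holds for all $c_j$ outside a fixed finite set. This gives (N1) and (N2). The words $yc_1yc_2\cdots$ show richness. Finally, if $u,v$ are legal and $uv$ is reduced, then the two standard paths leave their common coset along different edges, so (N3) follows from the shape of standard triangles.

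Let $\mathbb S$ be the disjoint union of the group $C$, with all its elements named, and the set $J$, with all relations on it. We claim that $\X$ is definable in $\mathbb S$. This is clear for inversion and legality. Consider a relation $c_1y_1\cdots c_ny_n=1$, with $c_j\in C$ and $y_j\in J$. It traces a cycle of adjacent cosets. If these cosets are distinct, the triangle inequality around the cycle gives $d(1,c_j)\le n\kappa$ for all $j$. The $c_j$ then range over a finite set, and for each choice of them the condition is a relation on $J$. If two of the cosets coincide, then some proper subword $y_jc_{j+1}\cdots y_l$ equals an element $c\in C$. The relation then splits along $c$ into two relations with fewer letters from $J$. By induction on $n$, this gives a formula defining the relation.

Replace $C$ by $C'$ to get $\mathbb S\prec\mathbb S'$, and hence $\X\prec\X'$. The group $G(\X')$ is generated by $H$ and $C'$. The formulas just described show that each of its defining relations follows from the relations of $H$ and of $C'$. So $G(\X')=H'$. Both normal forms are rich, and Theorem~\ref{transfer} gives $H\prec H*F_\omega\prec H'*F_\omega$ and $H'\prec H'*F_\omega$. Hence $H\prec H'$.
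\end{proof}

A non-trivial torsion-free abelian group $C$ is pure in $C\oplus\Q$ and has the same Szmielew invariants, so $C\prec C\oplus\Q$ \cite{EF72}. Lemma~\ref{qext} and the elementary chain theorem now give the following.

\begin{corollary}\label{chains}
Let $H$ be a non-abelian toral relatively hyperbolic group, and let $H'$ be the union of a finite or infinite sequence of successive $\Q$-extensions of $H$. Then $H\prec H'$ and $H\prec H'*F_\omega$.
\end{corollary}

\subsection{Actions on trees}

Let a countable torsion-free group $\Lambda$ act on a simplicial tree. A \emph{window} is an unoriented segment of length $4$ with trivial pointwise stabilizer. Assume that windows exist. Since $\Lambda$ is torsion-free, it acts freely on them.

For distinct windows $w,w'$ we define a segment $\sigma(w,w')$. If they lie in a common segment, it is the smallest one. Otherwise it is the segment between their centers, extended by $w$ or by $w'$ if it contains half of that window. The \emph{chain} from $w$ to $w'$ consists of $w$, the other windows contained in $\sigma(w,w')$ in their natural order, and $w'$.

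Consider the groupoid whose objects are the orbits of windows and whose arrows are the orbits of ordered pairs of windows. Its vertex group is $\Lambda$. Identifying all its objects gives a group $\Lambda^+$, which is the free product of $\Lambda$ and a free group with one generator for each object but one. Each element of $\Lambda^+$ is uniquely a product of non-identity arrows, no two consecutive ones being composable. Take the orbits of two-term chains as letters, and spell each arrow by its chain.

\begin{lemma}\label{windows}
These spellings form a normal form on $\Lambda^+$.
\end{lemma}

\begin{proof}
An element that exchanges two windows has trivial square, so no letter is its own inverse. Property (N2) holds by construction.

If $z$ is an interior term of the chain from $w$ to $w'$, then $\sigma(w,z)$ is the initial part of $\sigma(w,w')$ ending with $z$, and $\sigma(z,w')$ is the terminal part beginning with $z$. So consecutive terms of a chain form a chain. Conversely, suppose that every three consecutive terms of $w_0,\ldots,w_n$ form a chain. Then $\sigma(w_{j-1},w_j)$ and $\sigma(w_j,w_{j+1})$ overlap exactly in $w_j$, with coherent orientations. The union of these segments is therefore the segment $\sigma(w_0,w_n)$. The overlaps have length $4$, so each window in the union lies in one of the pieces. Thus $w_0,\ldots,w_n$ is a chain, which proves (N1).

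For (N3), we need only consider the chains from $w$ to $w'$ and from $w'$ to $w''$, where the two neighbors of $w'$ are distinct. Consider the tripod spanned by the three centers. Outside a uniformly bounded neighborhood of its branch point, the two chains running along a leg contain the same windows. The leg towards $w'$ contains no such window, since the neighbors of $w'$ differ. So the concatenation differs from the chain from $w$ to $w''$ in a bounded number of terms at the junction.
\end{proof}

\subsection{Towers}

\begin{theorem}\label{towers}
Let $H$ be a non-abelian toral relatively hyperbolic group and let $G$ be a tower over $H$. Then $H\prec G$.
\end{theorem}

It is enough to treat one floor. By Corollary~\ref{chains}, both $H$ and $H*\Z$ are elementary in $H*\Z*F_\omega$, so $H\prec H*\Z$. From now on $G$ is a floor with surface $\Sigma$ and retraction $r$. We will attach to $H$ an infinite ray of copies of $\Sigma$, each obtained from the previous one by a twist. In an ultrapower, the copies infinitely far along the ray will be attached to $H$ only along their boundaries, just as $\Sigma$ is in $G$.

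\begin{lemma}\label{first}
There are a group $H_2$, obtained from $H$ by finitely many $\Q$-extensions, and a homomorphism $\rho:G\to H_2$ that is the identity on $H$ and is injective on $\Pi$, such that $\rho(\gamma)$ generates its own centralizer for some two-sided essential simple closed curve $\gamma$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{multitwist} to $r$, and let $a_1,\ldots,a_s$ be the curves of $\delta$. Extend the centralizer of each $r(a_j)$ by $\Q$ to get a group $H_1$, and let $q_j$ be a non-zero element of the $j$th new summand. Twist $r$ along each $a_j$ by $q_j$ to get $\rho_1:G\to H_1$ fixing $H$. The substitution $q_j\mapsto r(a_j)^n$ defines a homomorphism on $\ang{H,q_1,\ldots,q_s}$ that turns $\rho_1$ into $r\delta^n$, up to conjugation. So $\rho_1$ is injective on $\Pi$.

Either $\Sigma$ contains a once-punctured torus, or it is a sphere with at least four holes, some of them capped by M\"obius bands. Accordingly there are two-sided essential curves $\alpha,\gamma$, with $\alpha$ not a proper power, that intersect minimally either once or twice with opposite signs. Let $A$ be the centralizer of $\rho_1(\alpha)$ and $H_2=H_1*_A(A\oplus\Q)$. Twist $\rho_1$ along $\alpha$ by a non-zero $q\in\Q$ to get $\rho$.

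If $g\in\Pi$ does not cross $\alpha$, then $\rho(g)$ is conjugate to $\rho_1(g)$. Otherwise $\rho(g)$ is conjugate to a word $h_1q^{\pm1}\cdots h_lq^{\pm1}$, with one letter $q^{\pm1}$ for each crossing. Since $\rho_1$ is injective on $\Pi$, no $h_j$ lies in $A$, and the word is cyclically reduced. So $\rho$ is injective on $\Pi$. For $\gamma$ the word has the form $hq^{\pm1}$ or $hqh'q^\mo$, which is not a proper power. The amalgam is acylindrical, so the centralizer of this hyperbolic element is cyclic.
\end{proof}

Let $c_n=\gamma$ for even $n\in\Z$. For odd $n$, let $c_n$ be the image of $\gamma$ under a fixed high power of a pseudo-Anosov homeomorphism. These two curves fill $\Sigma$, so an element that crosses neither is peripheral. Put
$$
V_n=\Pi*_{\ang{c_n}}\big(\ang{c_n}\oplus\Q\big),
$$
and let $\tau_n:\Pi\to V_n$ be the twist of the inclusion along $c_n$ by $1\in\Q$. This twist extends to an automorphism of $V_n$. It is a conjugation on each component of $\Sigma\setminus c_n$. Both it and its inverse send the elements that cross $c_n$ to hyperbolic elements of the amalgam. Hence the action of $V_n$ on $V_n/\Pi\sqcup V_n/\tau_n(\Pi)$ has the following properties.
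\begin{enumerate}[(a)]
\item An element that fixes two cosets does not cross $c_n$, when viewed in the copy of $\Pi$ that stabilizes either of them.
\item A non-trivial peripheral element fixes exactly one coset of each kind, and it is peripheral, for the same boundary component, in both stabilizers.
\end{enumerate}

Glue $V_n$ to $V_{n+1}$ by identifying $\tau_n(\Pi)\le V_n$ with $\Pi\le V_{n+1}$. Let $V$ be the fundamental group of the resulting line of groups, and define
$$
H_\infty=\big(H_2*_\Pi V_0\big)*_\Pi V_1*_\Pi V_2*_\Pi\cdots,
\qquad
G_\infty=\big(G*_HH_\infty\big)*_\Pi V.
$$
In $H_\infty$ we identify $\Pi\le V_0$ with $\rho(\Pi)$. In $G_\infty$ we use a separate copy of $V$, and identify its subgroup $\Pi\le V_0$ with $\Pi\le G$.

\begin{lemma}\label{infinity}
We have $H\prec H_\infty*F_\omega$ and $G\prec G_\infty*F_\omega$.
\end{lemma}

\begin{proof}
Attaching $V_0$ to $H_2$ is a $\Q$-extension by Lemma~\ref{first}. Suppose $V_n$ has just been attached. The element $\tau_n(c_{n+1})$ is not conjugate into $\Pi$ in $V_n$, so its centralizer lies in $V_n$, and there it generates its centralizer. Hence attaching $V_{n+1}$ is a $\Q$-extension too.

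The boundary subgroups of $\Pi$ form a malnormal family. So attaching $\Sigma$ along its boundary does not enlarge these centralizers, and $c_0,c_{-1}\in\Pi\le G$ generate their own centralizers. The same argument, applied to the ray and to both directions of the line in turn, builds $G_\infty$ from $G$ by a sequence of $\Q$-extensions. Now apply Corollary~\ref{chains}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{towers}]
View $H_\infty$ as the fundamental group of a ray of groups, with \emph{root} $H_2*_\Pi V_0$ and further vertices $V_1,V_2,\ldots$. To get $G_\infty$, add the line of groups defining $V$, and join its vertex $V_0$ to the root by one cyclic edge for each boundary component of $\Sigma$. We call these edges \emph{tubes}. Let $\Lambda$ be $H_\infty$ or $G_\infty$, and let $\CT$ be its Bass--Serre tree.

A \emph{strand} is a lift of the ray or of the line that is fixed by a boundary subgroup of its edge groups. By (b), each edge with stabilizer $\Pi$ lies in exactly one strand for each maximal boundary subgroup of that stabilizer.

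Let a segment of length $3$ have middle edge $e$. If $e$ is a tube, then the stabilizer of the segment lies in a boundary subgroup. If not, then by (a) its elements cross neither of the two filling curves in $\Stab(e)\cong\Pi$. (At a root vertex, apply (a) to the factor $V_0$.) So the stabilizer again lies in a boundary subgroup. It follows that distinct strands share at most two edges. It also follows that there are infinitely many orbits of windows, since a segment of length $4$ that turns back at its center over some $V_n$ is a window.

Now take a segment of length at least $4$ that contains no window. By (b), it follows a strand through each interior vertex that is not a root, except that it may pass between a strand and the unique tube attached to it with the same stabilizer. Having left a root vertex, it can never reach another one. So it lies in the union of at most two strands and two tubes. Conversely, a strand contains no window.

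Let $\CU$ be a non-principal ultrafilter on $\mathbb N$, and pass to the action of $\Lambda^\CU$ on $\CT^\CU$. Call the classes of vertices at finite distance from one another \emph{galaxies}. Let $\CY$ be the bipartite incidence graph of galaxies and strands of $\CT^\CU$. Galaxies are disjoint and convex, and distinct strands share at most two edges, so $\CY$ is a forest. Let $\CY_0$ be the component containing the galaxy of $\CT$, and let $B\le\Lambda^\CU$ be its stabilizer. Every galaxy has a translate in $\CY_0$, as one sees by following a strand. By the previous paragraph, two windows of $\CT^\CU$ are joined by a finite chain if and only if their galaxies lie in the same component of $\CY$.

Let $\X$ be the letter structure from Lemma~\ref{windows}. The group $\Lambda^+(\X^\CU)$ comes from the groupoid of finite chains in $\CT^\CU$. This groupoid is connected, has vertex group $B$, and has $\mathfrak c=2^{\aleph_0}$ objects. By Theorem~\ref{transfer}(1),
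\begin{equation}\label{bounded}
\text{a tuple in $\Lambda$ satisfies the same formulas in $\Lambda*F_\omega$ and in $B*F_{\mathfrak c}$.}
\end{equation}

It remains to read off $B$ from its action on the tree $\CY_0$. The orbits of galaxies correspond to the connected components of the ultrapower of our graph of groups, and their stabilizers are the fundamental groups of these components. One component contains the root. Each of the other $\mathfrak c$ components is a copy of the line with vertex groups $V_n^\CU$, $n\in\Z$. Denote the fundamental group of this line by $\hat V$. Over the ray, and over the line if it is present, there is one orbit of strands for each boundary subgroup $\partial_j$ of $\Sigma$, with stabilizer $\partial_j^\CU$. In $B\backslash\CY_0$, this orbit is joined by a single edge, with the same group, to each component that it meets.

Thus $B$ is obtained from the group of the root component by attaching $\mathfrak c$ copies of $\hat V$, each by one edge for every $\partial_j^\CU$. Let $\hat H$ be the group of the root component for $\Lambda=H_\infty$. For $\Lambda=G_\infty$ the corresponding group is $\hat H$ with one copy of $\hat V$ attached by the tubes. All the attaching subgroups are conjugate to the groups $\partial_j^\CU\le H^\CU\le\hat H$, because $\rho$ fixes $H$. After sliding edges, $B$ is in both cases $\hat H$ with $\mathfrak c$ copies of $\hat V$ attached along these subgroups. So the two groups $B$ are isomorphic by a map that fixes $H$.

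By (\ref{bounded}) and Lemma~\ref{infinity}, a tuple in $H$ satisfies the same formulas in $H$, $H_\infty*F_\omega$, $G_\infty*F_\omega$ and $G$.
\end{proof}

\section{Elementary equivalence}

\begin{theorem}\label{classification}
Two non-abelian toral relatively hyperbolic groups are elementarily equivalent if and only if their cores are isomorphic. In particular, this holds for non-abelian limit groups.
\end{theorem}

By Theorems~\ref{cores} and~\ref{towers}, such a group is elementarily equivalent to the free product of its core with $F_2$. This proves one implication. For the other, we may assume that the two groups $G,G'$ are free products of one-ended prototypes and $F_2$. The factors need not be co-Hopfian, so we must do more than embed them in one another.

Let $P$ be a non-abelian one-ended factor of $G$ or $G'$. It acts cocompactly on a bipartite tree $\CT_P$ with the following properties.
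\begin{itemize}
\item (J1) The \emph{abelian} vertices have distinct maximal abelian stabilizers, and every non-cyclic maximal abelian subgroup occurs. The other vertex groups are finitely generated and non-abelian, and the incident edge groups are maximal abelian in them. Each is either \emph{rigid} or the group of a non-exceptional \emph{surface}, with one orbit of edges for each boundary component.
\item (J2) Rigid vertex groups and edge groups are elliptic in every splitting over root-closed abelian subgroups in which the non-cyclic abelian subgroups are elliptic.
\item (J3) A finite-index subgroup $\Aut^0(P)\le\Aut(P)$ preserves the conjugacy class of each vertex group, and acts by conjugation on each rigid vertex group and each edge group.
\end{itemize}
This is the canonical JSJ tree \cite[Theorem~9.18]{GL17}, \cite[Section~4]{GL15}, with the following adjustments. We add leaves for the missing abelian subgroups. We cut each once-punctured Klein bottle, and the closed non-orientable surface of genus $3$, along its canonical curve. We count the remaining exceptional surfaces as rigid. This is harmless, since their mapping class groups are finite and their essential two-sided curves bound M\"obius bands.

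\begin{definition}
A homomorphism from $P$ is \emph{admissible} if each surface group has non-abelian image and, for each non-cyclic abelian vertex group $A$, no element of $A\setminus2A$ maps to a square. Two admissible homomorphisms are \emph{related} if they agree up to conjugation on each rigid vertex group and on each edge group. A \emph{class} is an equivalence class of this relation.
\end{definition}

Since $P$ is finitely presented, both notions are first-order conditions on the images of its generators. The inclusion of $P$ is admissible. An admissible map to a torsion-free group is injective on each non-cyclic $A$, because its kernel there is a direct summand.

\begin{lemma}\label{rigidity}
Let $P$ be a factor of $G$ as above, and let $h:P\to G$ be related to the inclusion.
\begin{enumerate}
\item $h$ embeds $P$ in a conjugate of $P$.
\item If $h$ maps each non-cyclic abelian vertex group onto a maximal abelian subgroup, then $h(P)$ is a conjugate of $P$.
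\item Two finite tuples in $P$ whose images are conjugate in $G$ are conjugate in $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $h$ maps each surface group $\Pi$ isomorphically onto a conjugate of itself. If $h(\Pi)$ lies in a conjugate of $P$, this holds because $P$ is a prototype. Suppose it does not. Let $\Pi$ act through $h$ on the Bass--Serre tree of the free product $G$. Its boundary subgroups are elliptic, so $h$ kills a non-empty family of disjoint essential curves dual to the action. Pinching them gives a proper quotient $\Pi_1*\cdots*\Pi_s*F_l$ of $\Pi$, with each $h(\Pi_j)$ elliptic. Since $h(\Pi)$ is not elliptic, either two of the pieces have boundary, or $l>0$, or some closed piece has infinite fundamental group and so maps onto $\Z$. In each case we can map the quotient to $P$ with non-abelian image, using conjugates of $h$ on the pieces with boundary. This is impossible for a prototype.

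Consider the $G$-forest of translates of $\CT_P$. The map $h$ sends each non-abelian vertex group isomorphically onto the stabilizer of a vertex in the same orbit. By the CSA property, it embeds each abelian vertex group in the stabilizer of a vertex in the same orbit. This defines an $h$-equivariant map on the vertices of $\CT_P$. It preserves adjacency and is bijective on the edges at each non-abelian vertex. At a rigid vertex this is clear. At a surface vertex, only peripheral elements fix edges, so $h$ permutes the finitely many conjugacy classes of maximal boundary subgroups. In particular, the induced map of the quotient graph is bijective on edges.

Suppose two edges at an abelian vertex with group $A$ have the same image. Then they are $e$ and $xe$ for some $x\in A$, and $h(x)\in h(\Stab(e))$. Since $h$ is injective on $A$, we have $xe=e$. So $\CT_P$ embeds in one of its translates, which proves (1). Under the hypothesis of (2), the embedding is locally surjective and $h$ is onto on all vertex groups, which proves (2).

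For (3), assume $h(P)\le P$, and let $\CT'\subset\CT_P$ be the image tree. Let $g$ conjugate $h(x)$ to $h(y)$, where $x$ is non-trivial. Then $g\in P$. If $\ang{h(x)}$ is not elliptic, let $v$ be a non-abelian vertex of its minimal subtree. Otherwise let $v$ be the unique abelian vertex that it fixes or, if there is none, its unique fixed vertex. Both $v$ and $gv$ lie in $\CT'$, so they are in the same $h(P)$-orbit, and $g\in h(P)\Stab(v)$. But $\Stab(v)$ either lies in $h(P)$ or centralizes $h(x)$.
\end{proof}

Say that a class \emph{avoids} a set $E\subset P$ if no member of the class kills an element of $E$.

\begin{lemma}\label{finite}
Let $H$ be a non-abelian toral relatively hyperbolic group. Only finitely many classes of homomorphisms $P\to H$ contain an embedding. Moreover, there is a finite $E\subset P\setminus\set1$ such that every class avoiding $E$ consists of embeddings.
\end{lemma}

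\begin{proof}
Let $f_n:P\to H$ be admissible and pairwise unrelated. We claim that there are $\alpha_n\in\Aut^0(P)$ and $g\ne1$ such that $f_n\alpha_n(g)=1$ for infinitely many $n$. The first assertion follows from the claim. Since $f_n\alpha_n$ is related to $f_n$, the claim also shows that only finitely many classes avoid a large enough finite $E\subset P\setminus\set1$. Enlarging $E$ then gives the second assertion.

Suppose the claim fails. Then $(f_n\alpha_n)$ has trivial stable kernel for every choice of $\alpha_n\in\Aut(P)$, because $\Aut^0(P)$ has finite index. The group $H$ acts acylindrically on its relative Cayley graph \cite[Proposition~5.2]{Osi16}. By the shortening argument \cite[Theorem~5.29]{GH19}, a sequence of homomorphisms from a one-ended group that has trivial stable kernel, and is shortest under automorphisms and conjugation, cannot diverge in this graph. So, after passing to a subsequence and conjugating, the maps $f_n\alpha_n$ send the generators of $P$ to elements of bounded relative length. Correcting by coset representatives, we may assume $\alpha_n\in\Aut^0(P)$.

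Let $A_1,\ldots,A_s$ be the peripheral subgroups of $H$. The ultralimit embeds $P$ in $\ang{H,A_1^\CU,\ldots,A_s^\CU}\le H^\CU$. This subgroup is the amalgam of $H$ with the $A_j^\CU$ along the $A_j$, because relations of bounded relative length have bounded relative area. By (J2), the rigid vertex groups and edge groups of $P$ are elliptic in this amalgam. The rigid groups are non-abelian, so they are conjugate into $H$. So are the boundary subgroups of the surfaces, since otherwise a subsurface with non-abelian group would fix a vertex of type $A_j^\CU$. Hence, on each rigid vertex group and edge group, $\CU$-almost all $f_n$ agree up to conjugation with one fixed homomorphism. These $f_n$ are related, a contradiction.
\end{proof}

We also need a way to adjust homomorphisms. For a non-cyclic abelian vertex group $A$, let $A_0$ be its smallest direct summand containing the incident edge groups. A homomorphism to a CSA group can be redefined freely on a complement of $A_0$, with values in the centralizer of the image of $A_0$. This does not change it on the other vertex groups of the graph of groups. By the CSA property and uniqueness of roots, a map related to the inclusion is a conjugation on $A_0$.

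\begin{proof}[Proof of Theorem~\ref{classification}]
Suppose $G\equiv G'$, and let $\GG$ be a common elementary extension. Let $P$ be a non-abelian one-ended factor of $G$, with inclusion $\iota$. Take $E$ from Lemma~\ref{finite} for the target $G'$. By Lemma~\ref{rigidity}, the class of $\iota$ avoids $E$ in $G$, and hence in $\GG$. In $G'$ only finitely many classes avoid $E$, so they account for all such classes in $\GG$. Thus $\iota$ is related in $\GG$ to an embedding $f_1:P\to G'$. After conjugation, $f_1(P)$ lies in a non-abelian one-ended factor $P'$ of $G'$.

Likewise, the inclusion $\iota'$ of $P'$ is related in $\GG$ to a map $f_2:P'\to G$ whose class consists of embeddings. Let $A'$ be a non-cyclic abelian vertex group of $P'$, and let $A$ be the maximal abelian subgroup of $G$ containing $f_2(A')$. The map $f_2$ is a conjugation in $\GG$ on $A_0'$. By elementarity, $|A/2A|=|A'/2A'|$ and $f_2(A_0')$ is root-closed in $A$. So we can adjust $f_2$, within its class, to map each such $A'$ isomorphically onto a maximal abelian subgroup. Fix one such $f_2$ for each $P'$.

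Let $\CF$ be a finite set of admissible embeddings $P\to P'$ that represents every class containing one. Let $g:P'\to G'$ be related to $\iota'$. If $f\in\CF$, then $gf$ is an admissible embedding into a conjugate of $P'$, by Lemma~\ref{rigidity}(1). By Lemma~\ref{rigidity}(3), composition with $g$ is injective on these classes, and so permutes them. Hence $G'$ satisfies the first-order statement
\begin{center}
for every $g$ related to $\iota'$, there is $f\in\CF$ such that $gf$ is related to $f_1$.
\end{center}
Apply it in $\GG$ to $g=f_2$. We get $f:P\to P'$ such that $h=f_2f$ is related to $\iota$ in $\GG$, and hence in $G$.

Let $A$ be a non-cyclic abelian vertex group of $P$, and let $A'$ be the maximal abelian subgroup of $P'$ containing $f(A)$. Then $f_2$ maps $A'$ isomorphically onto a conjugate of $A$, and it maps $f(A_0)$ onto the corresponding conjugate of $A_0$. So we can adjust $f$ to map each such $A$ isomorphically onto $A'$. The new $h$ is still related to $\iota$, and by Lemma~\ref{rigidity}(2) its image is a conjugate of $P$. The one-ended subgroup $f_2(P')$ contains this conjugate, so it equals it. Therefore $P'\cong P$.

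Since $f_2(P')$ determines $P$, distinct factors $P$ give distinct factors $P'$. By symmetry, $G$ and $G'$ have the same non-abelian one-ended factors, with the same multiplicities. Finally, for $n\ge2$, the number of conjugacy classes of maximal abelian subgroups of rank $n$ is finite. It is determined by the theory, since these subgroups are the centralizers $A$ of non-trivial elements with $|A/2A|=2^n$. Subtracting the classes that lie in non-abelian factors leaves the number of factors $\Z^n$. So the cores are isomorphic.
\end{proof}

\end{document}
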